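\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathsf D}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}
\newcommand{\sh}{\mathsf h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}

\title{Analytic Regularity and Local Uniqueness\\ in the Nonlinear Calder\'on Problem}
\author{Claude}
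\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in dimension $n\geq 3$ the Dirichlet-to-Neumann map of a smooth Riemannian metric is a classical analytic pseudodifferential operator near a boundary point if and only if the metric is analytic up to the boundary near that point, in boundary normal coordinates. The same holds for a smooth potential in an analytic background. Such an equivalence was known only for the linearization with respect to the potential. It follows from a multidimensional local Borg--Marchenko theorem: a smooth metric, or a bounded potential, whose boundary map differs from that of an analytic one by an analytic kernel must agree with it near the boundary point. We also show that the Green's function of a bounded potential can be continued from the exterior exactly up to the support of the perturbation, with no sign or jump condition. The proofs continue a mixed Green's kernel to a shrinking neighborhood of the diagonal.
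\end{abstract}

\section{Introduction}

Calder\'on's problem \cite{Ca} asks what voltage and current measurements on the surface of a body reveal about its conductivity. For smooth isotropic conductivities in dimension $n\geq3$ they reveal everything \cite{SyU}. Only the part of the body close to the surface is seen stably, however, since the effect of a buried inhomogeneity on rapidly oscillating voltages is exponentially small \cite{Ma}. This paper is about the converse: data that are known only up to exponentially small errors still determine the medium near the surface.

Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, of dimension $n\geq 3$, and let
\[
 P=-\Delta_g+q
\]
with $q$ real. We always assume that $0$ is not a Dirichlet eigenvalue, and write $\Lambda$ for the Dirichlet-to-Neumann (DN) map. Fix $p\in\del M$ and a chart of $\del M$ near $p$. It induces boundary normal coordinates $(x,t)$, in which $g=dt^2+h(x,t)$. We call $g$, or $q$, \emph{analytic near $p$} if in these coordinates it is the restriction to $t\geq0$ of a real-analytic function.

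The map $\Lambda$ is a pseudodifferential operator. For $q=0$ its symbol determines the Taylor series of $h$ at $t=0$ \cite{LU}, as in the earlier isotropic result \cite{KV}. This is the first step in the recovery of metrics that are known in advance to be analytic \cite{LU,LaU,LLS}. For smooth metrics, uniqueness from exact data on a boundary patch has recently been announced in \cite{OAI}, and uniqueness of a smooth potential on a known manifold in \cite{CJLT}.

If the coefficients are analytic near $p$, then $\Lambda$ is a classical \emph{analytic} pseudodifferential operator near $p$ \cite{BdM}. Sj\"ostrand and Uhlmann \cite{SjU} studied the reverse implication for the linearization of $\Lambda$ with respect to $q$ in a Euclidean domain. They showed that the linearized map is an analytic pseudodifferential operator exactly when the perturbation is analytic up to the boundary. Busch, Liimatainen and Uhlmann \cite{BLU} extended this to every analytic background. Both papers, like the earlier \cite{DKSU}, treat the data as an FBI transform of the unknown, which requires the problem to be linear. Our first result is the nonlinear statement, and it allows the metric itself to be the unknown.

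\begin{theorem}\label{thm:reg}
Let $n\geq3$ and let $g$ and $q$ be smooth.
\begin{enumerate}
\item Suppose $q=0$ near $p$. Then $\Lambda$ is a classical analytic pseudodifferential operator near $p$ if and only if $g$ is analytic near $p$.
\item Suppose $g$ is analytic near $p$. Then $\Lambda$ is a classical analytic pseudodifferential operator near $p$ if and only if $q$ is analytic near $p$.
\end{enumerate}
\end{theorem}

There is no smallness assumption, and nothing is assumed about the shape of the boundary. In two respects the linear theorems of \cite{SjU,BLU} remain stronger: they start from bounded perturbations, and they use the symbol along a single direction. We use smoothness and the whole symbol.

The main difficulty in Theorem~\ref{thm:reg} is to exclude perturbations that vanish to infinite order at the boundary. The formal symbol does not see them. Uniqueness theorems for exact data do not exclude them either, because the hypothesis does not specify $\Lambda$: it is unaffected by the addition of an arbitrary analytic kernel. What is needed is uniqueness modulo such kernels.

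\begin{theorem}\label{thm:BM}
Let $(M_j,g_j,q_j)$, $j=1,2$, have dimension $n\geq3$, with boundary charts identified near $p$. Let $g_1,g_2,q_1$ be smooth, and let $g_1,q_1$ be analytic near $p$. Assume one of the following:
\begin{enumerate}
\item[(A)] $q_2$ is smooth and $q_1=q_2=0$ near $p$;
\item[(B)] $g_2=g_1$ near $p$ in boundary normal coordinates, and $q_2\in L^\infty$.
\end{enumerate}
If the Schwartz kernel of $\Lambda_2-\Lambda_1$ is analytic near $(p,p)$, then $g_2=g_1$ and $q_2=q_1$ near $p$ in boundary normal coordinates.
\end{theorem}

In one dimension, Simon's local Borg--Marchenko theorem \cite{Si} says that two potentials agree near the endpoint exactly when their Weyl functions are exponentially close. Higher-dimensional versions have been proved for warped products, where the variables separate \cite{DKN}. Theorem~\ref{thm:BM} gives one without any symmetry.

\begin{corollary}\label{cor:exp}
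Let $g_1,g_2$ be smooth metrics on $M$, $n\geq3$, and let $q_1=q_2=0$. Suppose that $\del M$ carries an analytic structure for which $g_1$ is analytic near every boundary point. Let $\phi_k$ be the orthonormal eigenfunctions of the boundary Laplacian of $g_1$, with eigenvalues $\mu_k^2$. Then
\[
 \|(\Lambda_2-\Lambda_1)\phi_k\|_{L^2}\leq Ce^{-c\mu_k}\quad\text{for some }C,c>0\text{ and all }k
\]
if and only if $g_1$ and $g_2$ agree in boundary normal coordinates on a collar of $\del M$.
\end{corollary}

\begin{proof}
The estimate makes $\Lambda_2-\Lambda_1$ smoothing. The boundary metrics therefore agree, and $\Lambda_2-\Lambda_1$ is symmetric. Its matrix entries in the basis $\phi_k$ are then $O(e^{-c(\mu_j+\mu_k)/2})$. Such decay is equivalent to analyticity of the kernel \cite{Se}, so Theorem~\ref{thm:BM} applies. Conversely, if the collars agree, the two maps are analytic pseudodifferential operators with the same symbol, and their difference has an analytic kernel.
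\end{proof}

The local argument behind these results does not use analyticity, and it also locates the support of a perturbation. The probe method \cite{Ik} and its relatives find an inclusion by continuing the scattered part of the Green's function until it becomes singular. To know that it does become singular at the inclusion, one usually assumes a sign or jump condition. Indeed, a single scattered wave may continue far into the scatterer \cite{KS}. The Green's function as a whole never does.

\begin{theorem}\label{thm:supp}
Let $g$ and $q_1$ be smooth, let $q_2\in L^\infty(M)$, and let $G_1,G_2$ be the Dirichlet Green's functions. Let $O\subset\Omega\subset M^{\mathrm{int}}$ be non-empty connected open sets with $q_1=q_2$ on $O$. Then $(G_2-G_1)|_{O\times O}$ extends to $\Omega\times\Omega$ as a solution of $P_1u=0$ in each variable if and only if $q_1=q_2$ a.e.\ in $\Omega$.
\end{theorem}

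We comment on the origin of the method. Green's kernels and shrinking spheres are the tools of \cite{CJLT}, and Sections~\ref{sec:kernel} and~\ref{sec:local} should be expected to have much in common with the continuation arguments behind \cite{OAI,CJLT}. No novelty is claimed for that strategy, or for what it gives with exact data. We use no result from those papers and prove the local statement we need in full. The continuation step is modeled on the Hartogs and Lewy extension theorems. We use quantitative Runge approximation as in \cite{RS} and identify points through harmonic functions as in \cite{LLS}. Our main estimate is a relative of the weighted Pestov identities of \cite{PS}.

\subsubsection*{Sketch of the proof of Theorem \ref{thm:reg}}

A Cauchy--Kovalevskaya argument for the Borel transform of the symbol shows that the Taylor series of $g$ at the boundary converges. Call its sum $g_1$, and write $g_2=g$. The two DN maps differ by an analytic kernel. After extending both metrics by $g_1$ to an exterior region $W$, we can absorb this kernel into a local fundamental solution of $P_1$. The two fundamental solutions then agree on $W\times W$.

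It follows that every $P_1$-solution $u$ continues from $W$ as a $P_2$-solution $Tu$. The value $Tu(x)$ depends only on $u$ near a convex set $S_x$. A maximum principle confines $S_x$ to a ball of radius $r(x)$ about $x$, provided that $g_2-g_1=O(r^3)$. In the other direction, an $L^2$ estimate for the density representing $Tu(x)-u(x)$ on the boundary of that ball gives $g_2-g_1=O(r^4)$. We can therefore let $r\to0$.

\subsubsection*{Outline of the paper}

In Section~\ref{sec:kernel} we state the main local result, Theorem~\ref{thm:local}, and construct the mixed kernel. Section~\ref{sec:local} proves it and deduces Theorems~\ref{thm:BM} and~\ref{thm:supp}. Section~\ref{sec:symbol} constructs the analytic comparison metric and proves Theorem~\ref{thm:reg}. The appendix collects facts on Carleman estimates, harmonic polynomials and conformal maps.

\subsection{Notation and definitions}

We take $-\Delta_g\geq0$, and kernels refer to the Riemannian volume.

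\begin{definition}
A \emph{formal classical analytic symbol} of order $1$ is a series $\sum_{j\geq0}\sigma_{1-j}(x,\xi)$ whose terms are homogeneous of degree $1-j$ in $\xi$, holomorphic on a fixed complex conic neighborhood, and bounded by $C^{j+1}j!$ for $|\xi|=1$. An operator is a \emph{classical analytic pseudodifferential operator near $p$} if, near $(p,p)$, its kernel differs by an analytic function from the oscillatory integral defined by a realization of such a symbol.
\end{definition}

Such operators preserve local analyticity, and two of them with the same formal symbol differ by an analytic kernel \cite{Sj}.

\begin{definition}
A \emph{fundamental kernel} for $P$ on an open set $B$ is the kernel of an operator $G:L^2_{\rm comp}(B)\to H^2_{\rm loc}(B)$ whose transpose has the same mapping property, and such that $PG$ and $GP$ are the identity on compactly supported functions.
\end{definition}

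\begin{definition}
A smooth function $\varphi$ with $d\varphi\neq0$ is \emph{strictly pseudoconvex} for $g$ at a point if
\begin{equation}\label{eq:psc}
 \Hess_g\varphi(\nabla\varphi,\nabla\varphi)+\Hess_g\varphi(X,X)>0\qquad\text{whenever } X\perp\nabla\varphi,\ |X|=|\nabla\varphi|.
\end{equation}
\end{definition}

This condition is invariant under conformal changes of $g$. It holds for $e^{\lambda\chi}$ if $d\chi\neq0$ and $\lambda$ is large.

A \emph{mixed solution} is a function $K(x,y)$, smooth in $y$ with values in $H^2_{\rm loc}$ in $x$, that satisfies $P_{2,x}K=0$ and $P_{1,y}K=0$.

\section{Construction of the mixed kernel}\label{sec:kernel}

Let $B\subset\mathbb R^n$ be a ball centered at $0$. Let $W\subset B$ be open, with $0\in\del W$ and $\del W$ smooth near $0$. Let $P_j=-\Delta_{g_j}+q_j$ on $B$, with $g_1,g_2,q_1$ smooth, and suppose that the coefficients agree on $W$. We consider two cases:
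\[
 \text{(A)}\quad q_1=q_2=0,\qquad\qquad\text{(B)}\quad g_1=g_2,\ \ q_2\in L^\infty .
\]

\begin{theorem}\label{thm:local}
Suppose that $P_1$ and $P_2$ have fundamental kernels on $B$ with $G_1=G_2$ on $W\times W$. In case (A) there is a diffeomorphism $F$ between neighborhoods of $0$, equal to the identity on $W$, with $g_2=F^*g_1$. In case (B) we have $q_1=q_2$ a.e.\ near $0$.
\end{theorem}

Choose coordinates in which $g_1(0)=I$ and $W=\{x_n<|x'|^2\}$, and put $U=B\setminus W$. We shrink $B$ to a ball $B_{5R}$ on which $|g_1-I|+R|\nabla g_1|$ is smaller than a dimensional constant and on whose subdomains the Dirichlet problem for $P_1$ is solvable. For small $R$ there is also a finite-dimensional space $\mathcal V$ of $P_1$-solutions on $B$ that realizes, at each point near $0$, every $2$-jet compatible with the equation. One obtains it by perturbing the harmonic polynomials of degree at most two.

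\begin{proposition}\label{prop:T}
There is a ball $N$ centered at $0$ with the following property. For every $P_1$-solution $u$ near $\overline B_{3R}$ there is a unique $P_2$-solution $Tu$ in $N$ with $Tu=u$ in $N\cap W$. Moreover $\|Tu\|_{L^2(N)}\leq C\|u\|_{L^2(B_{3R})}$.
\end{proposition}

\begin{proof}
Uniqueness is unique continuation. Let $\|u\|_{L^2(B_{3R})}=1$, and fix a ball $E\Subset W\setminus\overline B_{3R}$. Given $f\in L^2(B_R)$, put $w=G_1^tf$. If $\chi\in C_c^\infty(B_{3R})$ equals $1$ on $B_{2R}$, then $\langle u,f\rangle=\langle[P_1,\chi]u,w\rangle$. The function $w$ is a solution in the connected set $B\setminus\overline B_R$, so propagation of smallness (Appendix~\ref{app:carl}) gives
\[
 |\langle u,f\rangle|\leq C\big(e^{C_0j}\|G_1^tf\|_{L^2(E)}+e^{-j}\|f\|\big),\qquad j\geq0 .
\]
By the Hahn--Banach theorem there are $f_j\in L^2(E)$ with $\|f_j\|\leq Ce^{C_0j}$ and $\|u-G_1f_j\|_{L^2(B_R)}\leq Ce^{-j}$.

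The $P_2$-solutions $v_j=G_2(f_{j+1}-f_j)$ are $O(e^{C_0j})$ in $B_{3R}$. They are $O(e^{-j})$ in $W\cap B_R$, where $G_2$ may be replaced by $G_1$. Apply \eqref{eq:3ball} to a ball in $W$ that touches $\del W$ at $0$, with exponent close to $1$. This shows that $v_j=O(e^{-j/2})$ on a neighborhood $N$ of $0$. Hence $G_2f_j$ converges in $N$ to the required solution.
\end{proof}

Define the \emph{mixed kernel}
\[
 K(x,y)=T\big(G_1(\cdot,y)\big)(x),\qquad x\in N,\quad |y|>3R .
\]
It is a mixed solution. If $u$ is a $P_1$-solution in $B$ and $\chi\in C_c^\infty(B)$ equals $1$ near $\overline B_{3R}$, then $\chi u=G_1P_1(\chi u)$, and so
\begin{equation}\label{eq:rep}
 Tu(x)=\int K(x,y)P_1(\chi u)(y)\,dV_{g_1}(y).
\end{equation}
The uniqueness in Proposition~\ref{prop:T} gives
\begin{equation}\label{eq:cross}
 K(x,y)=G_1(x,y)\ \text{ if }x\in W,\qquad K(x,y)=G_2(x,y)\ \text{ if }y\in W .
\end{equation}

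In case (A) we make one further normalization. We have $T1=1$. Choose $\mathbf h=(h_1,\dots,h_n)$ in $\mathcal V^n$ with $d\mathbf h(0)$ invertible. Then $F=\mathbf h^{-1}\circ T\mathbf h$ is the identity on $W$, and hence a diffeomorphism near $0$. We use $F(x)$ as the new variable $x$ in $g_2$, $T$, $K$ and $G_2(x,\cdot)$, and shrink $N$. The relations above persist, and in addition
\begin{equation}\label{eq:norm}
 T1=1,\qquad Th_i=h_i\quad(1\leq i\leq n).
\end{equation}
Our goal in case (A) is now to prove that $g_2=g_1$ near $0$.

Call a compact convex set $A\subset B_{4R}$ \emph{admissible at $x_0\in N$} if the following holds. For every compact convex neighborhood $A'\subset B_{4R}$ of $A$, the kernel $K$ continues as a mixed solution to $N'\times(B\setminus A')$ for some neighborhood $N'$ of $x_0$. The complement of a union of two compact convex sets is connected. By unique continuation in $y$, two such continuations therefore agree where both are defined, and the intersection of two admissible sets is admissible. By compactness there is a smallest admissible set $S_{x_0}$. The set
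\[
 S=\{(x,y):x\in N,\ y\in S_x\}
\]
is relatively closed, and $K$ is a single-valued mixed solution on its complement. From \eqref{eq:cross},
\begin{equation}\label{eq:S0}
 S_x=\{x\}\ \text{ for }x\in W,\qquad S_x\subset U\cap\overline B_{3R}\ \text{ for }x\in U .
\end{equation}
In \eqref{eq:rep} we may now take any $\chi$ equal to $1$ near $S_x$. The formula then defines $Tu(x)$ for every $P_1$-solution $u$ near $S_x$, and we still have $P_2Tu=0$.

The next lemma is an analogue of Lewy's extension theorem.

\begin{lemma}\label{lem:ext}
Let $\varphi_2$ be strictly pseudoconvex for $g_2$ at $x_0$, let $\varphi_1$ be strictly pseudoconvex for $g_1$ at $y_0$, and let $\varphi_2(x_0)=\varphi_1(y_0)=0$. Let $K$ be a mixed solution in the part of a neighborhood of $(x_0,y_0)$ where $\varphi_2(x)+\varphi_1(y)>0$. Then there are $\epsilon>0$ and a mixed solution $K'$ in a full neighborhood of $(x_0,y_0)$ such that $K'=K$ wherever $\varphi_2(x)+\varphi_1(y)>\epsilon(|x-x_0|^2+|y-y_0|^2)$.
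\end{lemma}

\begin{proof}
Put $\tilde\varphi_2=\varphi_2-\epsilon|x-x_0|^2$ and $\tilde\varphi_1=\varphi_1-\epsilon|y-y_0|^2$. For small $\epsilon$ and $\delta$ these are strictly pseudoconvex on the closed balls $\overline N_2,\overline N_1$ of radius $2\delta$ about $x_0,y_0$. Let $\zeta_j\in C_c^\infty(N_j)$ equal $1$ on the concentric ball of radius $\delta$. Let $a=\epsilon\delta^2/8$, and let $N_j'$ be a still smaller concentric ball on which $|\tilde\varphi_j|<a$.

For $f_j\in L^2(N_j')$ and large integers $\tau$, the dual form of the Carleman estimate gives $w_{j,\tau}$ with
\[
 P_jw_{j,\tau}=f_j\ \text{ in }N_j,\qquad \|e^{-\tau\tilde\varphi_j}w_{j,\tau}\|\leq C\|e^{-\tau\tilde\varphi_j}f_j\|\leq Ce^{a\tau}\|f_j\| .
\]
The function $\alpha_{j,\tau}=f_j-P_j(\zeta_jw_{j,\tau})$ vanishes on the ball of radius $\delta$. By Caccioppoli's inequality, $\|e^{-\tau\tilde\varphi_j}\alpha_{j,\tau}\|\leq C\tau e^{a\tau}\|f_j\|$.

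Fix $0<a'\leq a$, and let $\chi$ be a function of $\varphi_2+\varphi_1$ that is $0$ below $a'$ and $1$ above $2a'$. Suppose $v\in H^2$ is compactly supported in $N_2$ and $\|e^{-\tau\tilde\varphi_2}v\|\leq Ce^{a\tau}$. Then
\begin{equation}\label{eq:small}
 \langle\chi K,P_2v\otimes\alpha_{1,\tau}\rangle=\langle[P_2,\chi]K,v\otimes\alpha_{1,\tau}\rangle=O(\tau e^{-4a\tau}),
\end{equation}
because $\tilde\varphi_2+\tilde\varphi_1\leq2a-\epsilon\delta^2=-6a$ on the support of the integrand. The same bound holds with the variables exchanged.

Since $\alpha_{j,\tau+1}-\alpha_{j,\tau}=P_j\big(\zeta_j(w_{j,\tau}-w_{j,\tau+1})\big)$, it follows that
\[
 \langle K',f_2\otimes f_1\rangle:=\lim_{\tau\to\infty}\langle\chi K,\alpha_{2,\tau}\otimes\alpha_{1,\tau}\rangle
\]
exists and is $O(\|f_1\|\|f_2\|)$. The same estimate shows that the limit depends neither on $a'$ nor on the choice of functions $w_{j,\tau}$ with weighted norm $O(e^{a\tau})$. In particular it is bilinear. If $f_j=P_j\phi$ with $\phi\in C_c^\infty(N_j')$, we may choose $w_{j,\tau}=\phi$, and then $\alpha_{j,\tau}=0$. So $K'$ solves both equations, and it is a mixed solution by elliptic regularity.

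Finally, suppose that $\min_{\operatorname{supp}f_2}\tilde\varphi_2+\min_{\operatorname{supp}f_1}\tilde\varphi_1>2a'$. Then
\[
 \langle K,f_2\otimes f_1\rangle-\langle\chi K,\alpha_{2,\tau}\otimes\alpha_{1,\tau}\rangle
 =\langle[P_2,\chi]K,\zeta_2w_{2,\tau}\otimes f_1\rangle+\langle\chi K,\alpha_{2,\tau}\otimes P_1(\zeta_1w_{1,\tau})\rangle .
\]
The second term tends to $0$ by \eqref{eq:small}. On the support of the first, $\tilde\varphi_2(x)$ is strictly smaller than $\min_{\operatorname{supp}f_2}\tilde\varphi_2$, so it tends to $0$ as well. Since $a'$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:touch}
Let $(x_0,y_0)\in S$, and let $\varphi_2,\varphi_1$ be strictly pseudoconvex for $g_2$ at $x_0$ and for $g_1$ at $y_0$, respectively. Suppose that $S_{x_0}$ lies in a smooth strictly convex body $A$ with $y_0\in\del A$ and outer conormal $d\varphi_1(y_0)$. Then the restriction of $\varphi_2(x)+\varphi_1(y)$ to $S$ does not have a local maximum at $(x_0,y_0)$.
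\end{proposition}

\begin{proof}
Otherwise Lemma~\ref{lem:ext} gives a mixed solution $K'$ near $(x_0,y_0)$. Let $V$ be a small ball centered at $y_0$, and let $A'$ be a thin neighborhood of $A$. The set $V\setminus A'$ is connected, and for $x$ near $x_0$ it contains an open set on which $K'(x,\cdot)=K(x,\cdot)$. So $K'=K$ on $V\setminus A'$, and $K$ continues to $y\in(B\setminus A')\cup V$. Therefore $A\cap\overline B_{7R/2}$ remains admissible after a small cap at $y_0$ is cut off. This contradicts $y_0\in S_{x_0}$.
\end{proof}

We shall apply this with $x_0\in U$ and $x_0\neq y_0$. By \eqref{eq:S0}, all points of $S$ near $(x_0,y_0)$ then have $x\in U$. It is thus enough to maximize over $x\in U$.

\begin{proposition}\label{prop:thin}
For every $\eps>0$ there is $\delta>0$ such that $|y-x|\leq\eps x_n$ whenever $x\in U$, $x_n\leq\delta$ and $y\in S_x$.
\end{proposition}

\begin{proof}
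The sets $U\cap\{x_n\leq\delta\}$ are compact and shrink to $\{0\}$ as $\delta\to0$.

\textbf{Step 1:} \emph{if $x^1\in U$ and $x^1_n=\delta>0$ is small, then $0\notin S_{x^1}$.} Let $e$ be a horizontal unit vector with $e\cdot x^1\geq0$, and put $x^*=x^1+2\sqrt\delta\,e$. Then $x^*\in W$ and $|x^*-x^1|<|x^*|$. Choose a radius $\varrho$ between these two numbers, and put $D=\overline B(x^*,\varrho)\subset N$. For large $\lambda$ and small $\epsilon$, let
\[
 \varphi_2(x)=\epsilon\big(e^{\lambda(\varrho^2-|x-x^*|^2)}-1\big),\qquad \varphi_1(y)=e^{-\lambda(y_n-|y|^2/2)}-1 .
\]
On $U\cap\overline B_{3R}$ we have $\varphi_1\leq0$, with equality only at $0$. Suppose $0\in S_{x^1}$. Then the maximum of $\varphi_2+\varphi_1$ over $S\cap\{x\in D\cap U\}$ is positive. It is attained with $x_0$ in the interior of $D$, and with $y_0$ so close to $0$ that $y_0\neq x_0$. The sublevel sets of $\varphi_1$ are balls, so this contradicts Proposition~\ref{prop:touch}.

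By compactness, $y_n$ has a positive lower bound on $S\cap\{x\in U,\ x_n=\delta\}$.

\textbf{Step 2.} Fix $s\in(0,1]$. For small $\eta>0$ let $d$ be the distance function of the hyperbolic metric $\hat g=(x_n+\eta)^{-2}|dx|^2$. Put $\Gamma(d)=d+\log(d-s)$ for $d>s$, and consider
\[
 \Psi(x,y)=\Gamma(d(x,y))-\lambda\log(x_n+\eta)\qquad\text{on }S\cap\{x\in U,\ x_n\leq\delta,\ d>s\},
\]
with $\lambda>0$ small. By Step~1, $\Psi\leq C_1$ where $x_n=\delta$, with $C_1$ independent of $\eta$. We claim that $\Psi\leq C_1$ everywhere.

If not, $\Psi$ attains its maximum $\Psi_0$ at a point $(x_0,y_0)$ with $x_{0,n}<\delta$. Near that point we have $d(x,y)\leq\Theta(x):=\Gamma^{-1}(\Psi_0+\lambda\log(x_n+\eta))$ on $S$. The first two derivatives of $\Gamma^{-1}$ are bounded by $1$. Hence the hyperbolic gradient and Hessian of $\Theta$ are $O(\lambda)$.

Let $f$ be the signed hyperbolic distance to the hyperplane bisecting $x_0$ and $y_0$, with $f(y_0)>0$. Then $f(y)-f(x)\leq d(x,y)$, with equality at $(x_0,y_0)$, and $\Hess_{\hat g}f=\tanh(f)(\hat g-df^2)$. Put $\varphi_1=f$ and $\varphi_2=-f-\Theta$. For the metric $\hat g$, the left side of \eqref{eq:psc} is at least $\tanh(s/2)-C\lambda$ for both functions, at $y_0$ and $x_0$ respectively. Replacing $|dx|^2$ by $g_j$ changes it by at most $C(|g_j-I|+(z_n+\eta)|\nabla g_j|)$ at the point $z$ in question. If this error and $\lambda$ are small in terms of $s$, we contradict Proposition~\ref{prop:touch}, with $A$ a hyperbolic ball centered at $x_0$.

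Thus $\Gamma(d)\leq C_1+\lambda\log(x_n+\eta)$, and so $d\leq2s$ when $x_n+\eta$ is small. Letting $\eta\to0$ gives $|y-x|\leq(e^{2s}-1)x_n$ for small $x_n$.

For $s=1$ the error is small enough by our choice of $R$, once $\delta$ is small. The result for $s=1$ shows that $y_0\to0$ as $\delta\to0$. The error therefore tends to $0$ with $\delta$ and $\eta$, and the argument applies to every $s$.
\end{proof}

\section{Local uniqueness}\label{sec:local}

In case (A), let $\cP_j=a_j^{ik}\del_i\del_k+b_j\cdot\del$ be the positive multiple of $\Delta_{g_j}$ with $\det a_j=1$. In case (B), let $\cP_1=\Delta_{g_1}-q_1$ and $\cP_2=\Delta_{g_1}$, so that $a_1=a_2$. Put $\fa=a_2-a_1$. This matrix is smooth and vanishes on $W$. In case (A), \eqref{eq:norm} gives $\cP_1h_i=\cP_2h_i=0$, and hence $|b_2-b_1|\leq C|\fa|$.

We shall choose small numbers $\eps$, $\delta_0$ and $\delta_1\leq\delta_0/4$ in this order, and let $\eta$ vary in $(0,\delta_1]$. Constants $C,c$ are independent of all four. Constants $C'$ may depend on $\eps$ and $\delta_0$, but not on $\delta_1$ or $\eta$. Put $L=U\cap\{x_n\leq\delta_0\}$. By Proposition~\ref{prop:thin} and the flatness of $\fa$ along $\del W$, we may assume that on $L$
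\begin{equation}\label{eq:start}
 S_x\subset\overline B(x,\eps x_n/20),\qquad |\del^\gamma\fa(x)|\leq\tfrac12(\eps x_n/2)^3\quad(|\gamma|\leq4).
\end{equation}

Fix a smooth function $H$ on $\mathbb R$ with $H'<0<H''$, such that $H(s)=-\log s$ for $s\geq1$ and $H(s)=3e^{-s}+\text{const}$ for $s\leq0$. Define functions of $x_n$ by
\[
 \psi=\log\frac1{\eps\eta}+H\Big(2+\frac{x_n-\delta_1}\eta\Big),\qquad r=e^{-\psi},\qquad\sigma=-\psi',\qquad\kappa=\psi'' .
\]
Write $s$ for the argument of $H$. Where $s\geq1$ we have $r=\eps(x_n-\delta_1+2\eta)$, $r\sigma=\eps$ and $\kappa=\sigma^2$. Where $s\leq1$ we have $\sigma\asymp e^{-s}/\eta$, $\kappa\asymp e^{-s}/\eta^2$ and $r\asymp\eps\eta\exp(-3e^{-s})$. Consequently, for $x_n\leq2\delta_0$,
\begin{equation}\label{eq:profile}
 |\psi^{(k)}|\leq C_k\sigma^k,\qquad\sigma\leq C\delta_0\kappa,\qquad r\sigma^3\leq C\eps\kappa .
\end{equation}
The functions $r,\sigma,\kappa$ change by bounded factors over distances $c/\sigma$. We also note that $r\geq\eps x_n/2$ for $x_n\geq2\delta_1$, and that $r\to0$ on $\{x_n<\delta_1\}$ as $\eta\to0$.

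We use a continuity argument for the statement
\begin{equation}\label{eq:I}
 S_x\subset\overline B(x,r/2)\quad\text{and}\quad|\del^\gamma\fa(x)|\leq r^3\qquad(x\in L,\ |\gamma|\leq4).
\end{equation}
It holds for $\eta=\delta_1$ by \eqref{eq:start}, since then $r=\eps(x_n+\delta_1)$. The first inclusion is easy to improve.

\begin{lemma}\label{lem:shrink}
If $\eps,\delta_0$ are small and \eqref{eq:I} holds, then $S_x\subset\overline B(x,r/4)$ for $x\in L$.
\end{lemma}

\begin{proof}
Let $\hat g=e^{2\psi}a_1^{-1}$. On a ball $B(x,2r(x))$, rescaled to unit size, $\hat g$ is $C^3$-close to the Euclidean metric. So its distance function $d$ is close to $|x-y|/r$, and its metric balls there are smooth and strictly convex.

Let $\Pi$ be a $2$-plane. Split $\nabla x_n$ into its components $\nabla^\Pi x_n$ along $\Pi$ and $\nabla^\perp x_n$ normal to $\Pi$. By the formula for a conformal change and \eqref{eq:profile}, the sectional curvature of $\hat g$ on $\Pi$ is
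\[
 -r^2\big(\kappa|\nabla^\Pi x_n|^2+\sigma^2|\nabla^\perp x_n|^2+O(\sigma)\big)\leq-c\kappa r^2 .
\]

Suppose that the maximum of $d$ on $S\cap\{x\in L\}$ exceeds $1/8$, and let it be attained at $(x_0,y_0)$. By \eqref{eq:start} we have $x_{0,n}<\delta_0$. Consider the hypersurface swept out by the geodesics normal to the segment $[x_0,y_0]$ at its midpoint. Let $f$ be the signed $\hat g$-distance to it, with $f(y_0)>0$. Again $f(y)-f(x)\leq d(x,y)$, with equality at $(x_0,y_0)$.

The second fundamental form of this hypersurface vanishes at the midpoint. The Riccati equation therefore gives $\Hess_{\hat g}f\geq c\kappa r^2$ at $y_0$ and $\Hess_{\hat g}f\leq-c\kappa r^2$ at $x_0$, on $(\nabla f)^\perp$. So $f$ is strictly pseudoconvex for $g_1$ at $y_0$. Passing from $a_1$ to $a_2$ changes the left side of \eqref{eq:psc} at $x_0$ by $O(r^3)$, so $-f$ is strictly pseudoconvex for $g_2$ at $x_0$. This contradicts Proposition~\ref{prop:touch}. Hence $d\leq1/8$ on $S$, which proves the lemma.
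\end{proof}

\subsection{An estimate for the transfer density}

Assume \eqref{eq:I}. We identify functions on the unit sphere $\Sp$ with their harmonic extensions. We use the inner product $(\cdot,\cdot)$, the norm $|\cdot|$ and the operators $\sD,\sJ,p_\alpha,k_\alpha,L_{\alpha\beta}$ of Appendix~\ref{app:harm}. Repeated Greek indices are summed.

Put $e=a_2^{1/2}$. For a $P_1$-solution $u$ near the ellipsoid $\{x+r(x)e(x)v:|v|\leq1\}$, write
\[
 \tilde u(x,v)=u(x+r(x)e(x)v),\qquad u_x=\tilde u(x,\cdot)|_\Sp .
\]
The set $S_x$ lies in the interior of this ellipsoid. By \eqref{eq:rep} and interior regularity there is thus a unique $t(x)\in C^\infty(\Sp)$ with
\begin{equation}\label{eq:t}
 Tu(x)-u(x)=(t(x),u_x)\qquad\text{for all such }u .
\end{equation}
The density $t$ is $H^2$ in $x$ near $L$, and it vanishes on $W$. On the collar $L\cap\{x_n\geq\delta_0/2\}$ its norms are bounded by $C'$, because there $r=\eps(x_n+c_0)$ with $|c_0|\leq\delta_0/4$.

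We have
\begin{equation}\label{eq:source}
 r^2\cP_2(Tu-u)(x)=(s(x),u_x),\qquad |s|\leq\begin{cases}C|\fa|&\text{in case (A)},\\ Cr^2(1+|t|)&\text{in case (B)}.\end{cases}
\end{equation}
Indeed, $\cP_2(Tu-u)$ equals $(\cP_1-\cP_2)u$ in case (A), and $q_2(Tu-u)+(q_2-q_1)u$ in case (B). Interior estimates give $r^j|\nabla^ju(x)|\leq C|u_x|$.

Let $\chi(x_n)$ be a cut-off equal to $1$ for $x_n\leq3\delta_0/4$ and supported in $x_n<\delta_0$.

\begin{proposition}\label{prop:main}
Fix $m\geq2$. If $\eps,\delta_0$ are small and \eqref{eq:I} holds, then
\[
 \int_L\kappa\,r^{2-2m}\chi^2|t|^2\,dx\leq C\int_Lr^{-2m}|s|^2\,dx+C' .
\]
\end{proposition}

\begin{proof}
Let $V_\alpha=e^i_\alpha\del_i$, so that $\cP_2=V_\alpha V_\alpha+c_\alpha V_\alpha$ with smooth $c_\alpha$, and put $\psi_\alpha=V_\alpha\psi$. For a positive function $\omega(x)$, write $O^k(\omega)$ for a family $A(x)$ of classical pseudodifferential operators of order $k$ on $\Sp$ such that each seminorm of $\del_x^\gamma A$ is $O(\omega\sigma^{|\gamma|})$ for $|\gamma|\leq4$.

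\textbf{Step 1: the equation for $t$.} In the variable $v$, the function $\tilde u$ solves the equation obtained by pulling back $r^2\cP_1$. This operator depends smoothly on the finitely many parameters $(x,r,\fa)$, and it equals $\Delta_v$ when $r=0$ and $\fa=0$. Its DN map is then a smooth family of pseudodifferential operators in the same parameters \cite[Chapter~7]{Ta}. By \eqref{eq:I} it equals $\sD+O^1(r)$.

The equation allows us to eliminate second normal derivatives. So any $v$-derivative of $\tilde u$ of order $k\leq2$, restricted to $\Sp$, is given by the corresponding operator for harmonic functions up to $O^k(r)$. In particular $\Delta_v\tilde u|_\Sp=O^2(r)u_x$.

By the chain rule,
\[
 V_\alpha\tilde u=\big(r^{-1}\del_{v_\alpha}-\psi_\alpha\,v\cdot\del_v+(e^{-1}V_\alpha e)v\cdot\del_v\big)\tilde u .
\]
Applying this once and twice, we find
\[
 V_\alpha u_x=\big(r^{-1}p_\alpha+O^1(\sigma)\big)u_x,\qquad
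 \cP_2u_x=\big(-2r^{-1}\psi_\alpha\sD p_\alpha+O^2(r^{-1}+\sigma^2)\big)u_x .
\]
Now apply $r^2\cP_2$ to \eqref{eq:t}. The traces $u_x$ are dense in $C^\infty(\Sp)$, so we obtain
\[
 r^2\cP_2t+2rk_\alpha(V_\alpha-\psi_\alpha\sD)t+O^1(r^2\sigma)V_\alpha t+O^2(r+r^2\sigma^2)t=s .
\]
Put $z=r^{-m}\chi t$ and $\fe=\sigma^{-1}+r\sigma$. Conjugating by $r^m$ gives $\cL z=r^{-m}\chi s$, up to terms supported in the collar whose norms are at most $C'$. Here
\begin{gather*}
 \cL=Y+2rX_m+Z,\qquad X_m=k_\alpha\big(V_\alpha-\psi_\alpha(\sD+m)\big),\\
 Y=-V_\alpha^*r^2V_\alpha,\qquad Z=O^1(r\fe)V_\alpha+O^2(r\sigma\fe).
\end{gather*}
It is therefore enough to prove that $\int\kappa r^2|z|^2\leq C\|\cL z\|^2$. By density we may take $z$ smooth.

\textbf{Step 2: the error terms.} We use
\[
 \|\cL z\|^2\geq\|\cL z\|^2-\|\cL^*z\|^2=\langle[\cL^*,\cL]z,z\rangle .
\]
Count $\sigma^{-1}V_\alpha$ as an operator of order one. Then $rX_m$ has order two and size $r\sigma$, while $Y$ and $Z$ have order two and size $O(r\sigma\fe)$. Only $Y$ contains two factors $V_\alpha$, and $Y$ is self-adjoint. All symbols are scalar, so commutators lower the order by one.

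It follows that every commutator in $[\cL^*,\cL]$ that involves $Y$ or $Z$ has order three and size $O(r^2\sigma^2\fe)$, and contains at most two factors $V_\alpha$. Put $w=rz$ and
\[
 \mathcal E(w)=|\sJ^{1/2}Vw|^2+\sigma^2|\sJ^{3/2}w|^2 .
\]
After one integration by parts, these commutators contribute at most $C\int\fe\,\mathcal E(w)$. Since $rX_m=X_{m-1}r$, we get
\begin{equation}\label{eq:comm}
 \|\cL z\|^2\geq4\big(\|X_{m-1}w\|^2-\|X_m^*w\|^2\big)-C\int\fe\,\mathcal E(w).
\end{equation}

\textbf{Step 3: the main term.} Write $\psi_\alpha=-\sigma n_\alpha$, where $n_\alpha=V_\alpha x_n$ and $|n|$ is close to $1$. In this step we treat the $V_\alpha$ as commuting skew-adjoint operators and the $n_\alpha$ as constants. The terms so neglected have relative size $\sigma^{-1}$, and are again bounded by $C\int\fe\,\mathcal E(w)$.

Let $\sM=\sD+m-1$, $B_\alpha=V_\alpha-\psi_\alpha\sM$ and $B_\alpha'=B_\alpha-\psi_\alpha$. Then
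\[
 X_{m-1}=k_\alpha B_\alpha,\qquad X_m^*=B_\alpha'^*p_\alpha,\qquad p_\alpha B_\beta=B_\beta'p_\alpha .
\]
By \eqref{eq:alg},
\begin{align*}
 \|X_{m-1}w\|^2&=\langle B_\alpha'^*B_\beta'p_\alpha w,p_\beta w\rangle+2\langle\sJ B_\alpha w,B_\alpha w\rangle+2\langle L_{\alpha\beta}B_\beta w,B_\alpha w\rangle,\\
 \|X_m^*w\|^2&=\langle B_\beta'B_\alpha'^*p_\alpha w,p_\beta w\rangle .
\end{align*}
We have $[B_\alpha'^*,B_\beta']=2\kappa n_\alpha n_\beta(\sD+m)$.

Put $p_n=n_\alpha p_\alpha$ and $\ell_\alpha=L_{\alpha\beta}n_\beta$. The operators $L_{\alpha\beta}$ are skew-adjoint, antisymmetric in $\alpha,\beta$, and commute with $\sD$. Integrating by parts in $x$, we find
\[
 \|X_{m-1}w\|^2-\|X_m^*w\|^2=2\int\mathcal Q(w)\,dx,
\]
where
\[
 \mathcal Q(w)=\kappa|p_n\sM^{1/2}w|^2+|\sJ^{1/2}Vw|^2+\sigma^2|n|^2|\sJ^{1/2}\sM w|^2+\kappa|n|^2(\sJ\sM w,w)+2\sigma(\ell_\alpha\sM w,V_\alpha w).
\]

This form is diagonal with respect to the degree. On a fixed degree, $\sJ$ and $\sM$ are comparable positive numbers $J$ and $M$. We bound the last term of $\mathcal Q$ by
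\[
 2\sigma M|\ell w||Vw|\leq J|Vw|^2+\sigma^2M^2J^{-1}|\ell w|^2 .
\]
Using $\sigma^2\geq c\kappa$ and Lemma~\ref{lem:harm}, we obtain
\[
 \mathcal Q(w)\geq\kappa M|p_nw|^2+\sigma^2M^2J^{-1}\big(J^2|n|^2|w|^2-|\ell w|^2\big)\geq c\kappa J^3|w|^2 .
\]
We also have the cruder bound $\mathcal Q(w)\geq\frac12J|Vw|^2-C\sigma^2J^3|w|^2$. Combine the two bounds, giving the second the weight $c\kappa/\sigma^2$. This yields
\[
 \mathcal Q(w)\geq c\,\kappa\sigma^{-2}\,\mathcal E(w).
\]

By \eqref{eq:profile}, $\fe\leq C(\delta_0+\eps)\kappa\sigma^{-2}$. The error terms are therefore absorbed, and \eqref{eq:comm} gives $\|\cL z\|^2\geq c\int\kappa|w|^2$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

The set of $\eta\in(0,\delta_1]$ for which \eqref{eq:I} holds is closed and contains $\delta_1$. It is open if \eqref{eq:I} implies the same bounds with smaller constants, because $r$ is positive and continuous in $(x,\eta)$ and $L$ is compact. Lemma~\ref{lem:shrink} provides this improvement for $S_x$.

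\begin{proof}[Proof in case (B)]
Here $\fa=0$, so \eqref{eq:I} holds for all $\eta$. Take $m=2$ in Proposition~\ref{prop:main}. By \eqref{eq:source}, the right side is at most $C\int\chi^2|t|^2+C'$. Since $\kappa r^{-2}$ is large, the first term is absorbed, and $\int r^{-2}\chi^2|t|^2\leq C'$.

Let $u\in\mathcal V$ satisfy $u(0)\neq0$. Then $|Tu-u|\leq C|t|$ by \eqref{eq:t}. Letting $\eta\to0$ gives $Tu=u$ on $U\cap\{x_n<\delta_1\}$. Thus $u$ solves both equations near $0$, and $q_1=q_2$ there.
\end{proof}

\begin{proof}[Proof in case (A)]
Assume \eqref{eq:I} and take $m=n+8$. Let $w$ run through the functions $Tu-u$, with $u$ in a basis of $\mathcal V$. These functions are smooth and do not depend on the parameters.

By \eqref{eq:norm}, in \eqref{eq:t} we may subtract from $u$ the combination of $1,h_1,\dots,h_n$ that has the same $1$-jet at $x$. Hence
\begin{equation}\label{eq:w}
 |w(x)|\leq Cr^2|t(x)| .
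\end{equation}

Next, let $Q$ be a symmetric matrix with $\tr(a_1(x)Q)=0$. Choose $u\in\mathcal V$ with $\nabla u(x)=0$ and $\nabla^2u(x)=Q$. Then $\tr(\fa Q)=\cP_2u=-\cP_2(Tu-u)$ at $x$. This controls $\fa$ modulo multiples of $a_1$. Since $\fa$ is small and $\det a_1=\det a_2$, it controls all of $\fa$:
\begin{equation}\label{eq:a}
 |\fa|\leq C\sum_w\big(|\nabla w|+|\nabla^2w|\big).
\end{equation}

For a fixed smooth function $f$ and a ball of radius $\ell$, Taylor's formula gives
\begin{equation}\label{eq:interp}
 \sup_{B_\ell}|\nabla^jf|\leq C\ell^{-j-n/2}\|f\|_{L^2(B_\ell)}+C_k\ell^k\qquad\text{for every }k,
\end{equation}
where $C$ also depends on $k$. Cover $L\cap\{x_n\leq\delta_0/2\}$, with bounded overlap, by balls of radius $\ell=\min(c/\sigma,r^{1/4})$ on which $\chi=1$. Apply \eqref{eq:interp} to $w$ with $k=4m$, and use \eqref{eq:w} and \eqref{eq:a}. This gives
\[
 \int_Lr^{-2m}|\fa|^2\leq C\int_L\frac{r^2}{\kappa\ell^4}\;\kappa r^{2-2m}\chi^2|t|^2+C' .
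\]
By \eqref{eq:profile},
\[
 \frac{r^2}{\kappa\ell^4}\leq C\,\frac{r^2\sigma^4+r}{\kappa}\leq C(\eps^2+\delta_0).
\]
All these integrals are finite for each $\eta>0$. We may therefore combine the last two displays with Proposition~\ref{prop:main} and \eqref{eq:source}, and absorb. The result is
\begin{equation}\label{eq:final}
 \int_Lr^{-2m}|\fa|^2\leq C' .
\end{equation}

Now apply \eqref{eq:interp} to $\fa$ on balls of radius $cr$. We obtain $|\del^\gamma\fa|\leq C'r^4$ for $|\gamma|\leq4$ on $L\cap\{x_n\leq\delta_0/2\}$. Choose $\delta_1$ so small that $C'r\leq1/2$ for $x_n\leq2\delta_1$. This is possible because $r\leq3\eps\delta_1$ there, and $C'$ does not depend on $\delta_1$. Then $|\del^\gamma\fa|\leq r^3/2$ for $x_n\leq2\delta_1$. For $x_n\geq2\delta_1$ the same bound follows from \eqref{eq:start}.

Thus \eqref{eq:I} improves, and it holds for all $\eta$. Letting $\eta\to0$ gives $\fa=0$ near $0$, and hence $\cP_1=\cP_2$. So $g_2=\lambda g_1$ for a positive function $\lambda$. Comparing the first-order terms gives $(n-2)\,d\lambda=0$. Since $\lambda=1$ on $W$, we conclude that $g_2=g_1$ near $0$.
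\end{proof}

\subsection{Proofs of Theorems \ref{thm:BM} and \ref{thm:supp}}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
Work in boundary normal coordinates $(x,t)$ with $p=0$. Extend $g_1$ and $q_1$ analytically to $t<0$, and use this extension for $g_2$ and $q_2$ as well. In case (A) the two DN maps have the same symbol. The metrics then have the same Taylor series at $t=0$ by \cite{LU}, so the extension of $g_2$ is smooth.

Attach the half-ball $W=\{t<0,\ |(x,t)|<\varrho\}$ to $M_j$ along $\Gamma=\{t=0,\ |x|<\varrho\}$. Let $G_W$ and $K_W$ be the Green's function and the Poisson operator of $W$, and let $\Lambda_W$ be its DN map on $\Gamma$. Take $\varrho$ so small that two conditions hold. First, the kernel $k$ of $\Lambda_2-\Lambda_1$ is holomorphic and bounded on a complex neighborhood of $\overline\Gamma\times\overline\Gamma$. Second, $\Lambda_W+\Lambda_j$ is coercive on the $H^{1/2}$ functions supported in $\overline\Gamma$. Let $R_j$ be its inverse.

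The Dirichlet Green's function $G_j$ of $M_j^{\rm int}\cup\Gamma\cup W$ then exists, and $G_j=G_W+K_WR_jK_W^t$ on $W\times W$. The resolvent identity gives
\[
 G_2-G_1=(K_WR_1)\,\tilde k\,(K_WR_1)^t\quad\text{on }W\times W,\qquad\tilde k=-k+kR_2k .
\]
The kernel $\tilde k$ is again holomorphic near $\overline\Gamma\times\overline\Gamma$.

Let $\phi$ be holomorphic and bounded on a fixed complex neighborhood of $\overline\Gamma$. Then $K_WR_1\phi$ is the restriction to $W$ of the single layer potential $G_1(\phi\,\delta_\Gamma)$. Let $v_\phi$ be the Cauchy--Kovalevskaya solution of $P_1v=0$ with $v=0$ and $\del_tv=\phi$ at $t=0$. It exists on a ball $B$ about $0$ that does not depend on $\phi$. Put
\[
 \mathcal C\phi=G_1(\phi\,\delta_\Gamma)+1_{\{t>0\}}v_\phi .
\]
The jumps of the normal derivatives of the two terms cancel. So $\mathcal C\phi$ is a $P_1$-solution in $B$, and it equals $K_WR_1\phi$ on $W\cap B$. The map $\mathcal C$ is linear and continuous.

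Applying $\mathcal C$ to $\tilde k$ in each variable gives a smooth function $E$ on $B\times B$. It solves $P_1E=0$ in each variable and equals $G_2-G_1$ on $W\times W$. Thus $G_1+E$ is a fundamental kernel for $P_1$ on $B$ that agrees with $G_2$ on $W\times W$, and Theorem~\ref{thm:local} applies.

This settles case (B). In case (A), the isometry $F$ fixes $t=0$ pointwise and preserves the normal geodesics. It is therefore the identity in boundary normal coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:supp}]
If $q_1=q_2$ in $\Omega$, then $G_2-G_1$ is itself the extension. Conversely, let $E$ be an extension. Let $O'$ be the largest connected open subset of $\Omega$ that contains $O$ and on which $q_1=q_2$ a.e. By unique continuation in each variable, $G_2=G_1+E$ on $O'\times O'$.

If $O'\neq\Omega$, there is a coordinate ball $W\subset O'$ whose boundary contains a point of $\Omega\setminus O'$. Apply Theorem~\ref{thm:local} at that point, with the kernels $G_1+E$ and $G_2$. It shows that $q_1=q_2$ nearby, which contradicts the maximality of $O'$.
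\end{proof}

\section{Local recovery of an analytic metric}\label{sec:symbol}

\subsection{An analytic comparison metric}

\begin{proposition}\label{prop:borel}
Let $g=dt^2+h$ be smooth, let $q=0$ near $p$, and let $n\geq3$. Suppose that the symbol of $\Lambda$ is a formal classical analytic symbol near $p$. Then there is an analytic $\tilde h(x,t)$ near $(p,0)$ with $\del_t^k\tilde h=\del_t^kh$ at $t=0$ for all $k$.
\end{proposition}

\begin{proof}
Write $\sh=h^{-1}$. All computations take place in formal power series in $t$ with coefficients smooth in $x$. For $\xi\neq0$ define a phase $\phi$ and amplitudes $b_j$ by
\begin{gather}
 \del_t\phi=-\big(-\sh(d_x\phi,d_x\phi)\big)^{1/2},\qquad\phi|_{t=0}=ix\cdot\xi,\label{eq:eik}\\
 \cT b_0=0,\qquad\cT b_{j+1}=-\Delta_gb_j,\qquad b_j|_{t=0}=\delta_{0j},\notag
\end{gather}
where $\cT=2\langle d\phi,d\,\cdot\,\rangle_g+\Delta_g\phi$. Then $e^{\lambda\phi}\sum\lambda^{-j}b_j$ is the formal harmonic extension of $e^{i\lambda x\cdot\xi}$. The symbol of $\Lambda$ is therefore given by $\sigma_1=|\xi|_h$ and $\sigma_{-j}=-\del_tb_j|_{t=0}$ for $j\geq0$.

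Introduce the formal Borel transform $A(x,t,s)=\sum_{j\geq1}b_js^{j-1}/(j-1)!$. It satisfies
\begin{equation}\label{eq:A}
 \Delta_gA=-\cT\del_sA,\qquad\Delta_gb_0=-\cT A|_{s=0}.
\end{equation}
Its Cauchy data at $t=0$ are $A=0$ and $\del_tA=-\sum_{j\geq1}\sigma_{-j}s^{j-1}/(j-1)!$. By hypothesis the last series converges to an analytic function of $(x,s)$ near $(p,0)$.

We use these objects for covectors $\xi_1,\dots,\xi_{n(n-1)/2}$ whose squares form a basis of the symmetric tensors. We claim that, together with $\sh$, they solve a determined Cauchy problem. Using \eqref{eq:eik} to compute $\del_t^2\phi$, we can write $\cT b_0=0$ as
\begin{equation}\label{eq:b0}
 \del_tb_0=-\frac{b_0}4\Big(\frac{\del_t\sh(d_x\phi,d_x\phi)}{\sh(d_x\phi,d_x\phi)}-\tr(h\,\del_t\sh)\Big)+\cdots .
\end{equation}
The dots stand for an analytic function of the $x$-derivatives of $\sh$ and $b_0$ of order at most one, and of those of $\phi$ of order at most two.

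The linear map
\[
 \mu\mapsto\Big(\frac{\mu(\xi_l,\xi_l)}{\sh(\xi_l,\xi_l)}-\tr(h\mu)\Big)_l
\]
on symmetric tensors is invertible. Indeed, an element of its kernel satisfies $\mu=\tr(h\mu)\sh$, and taking the trace gives $(n-2)\tr(h\mu)=0$. So \eqref{eq:b0} determines $\del_t\sh|_{t=0}$ from $\sigma_0$. Both $\sh|_{t=0}$ and $\del_t\sh|_{t=0}$ are thus analytic.

Differentiate \eqref{eq:b0} in $t$ and insert the result in the second equation of \eqref{eq:A}. By the same invertibility, the resulting equations can be solved for $\del_t^2\sh$. Next differentiate \eqref{eq:eik} twice and \eqref{eq:b0} once, substitute for $\del_t^2\sh$, and add the first equation of \eqref{eq:A}. We obtain a system that expresses
\[
 \del_t^2\sh,\qquad\del_t^3\phi_l,\qquad\del_t^2b_{0,l},\qquad\del_t^2A_l
\]
as analytic functions of the following quantities:
\begin{itemize}
\item the derivatives of $\phi_l$ of order at most three, with at most two derivatives in $t$;
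\item the derivatives of $\sh$, $b_{0,l}$ and $A_l$ of order at most two, with at most one derivative in $t$;
\item the restrictions to $s=0$ of $A_l$ and of its first derivatives.
\end{itemize}
All the Cauchy data are analytic.

Apart from the restrictions to $s=0$, this is a system of Cauchy--Kovalevskaya type in the variables $(t,x,s)$. Restriction to $s=0$ only deletes terms of a power series, so it preserves majorization. The proof by majorants therefore applies unchanged and gives an analytic solution near $(0,p,0)$. The system determines all $t$-derivatives at $t=0$ recursively, so this solution has the same $t$-jets as our formal one. The inverse of its component $\sh$ is the required $\tilde h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}

\begin{proof}
If $g$ and $q$ are analytic near $p$, then $\Lambda$ is a classical analytic pseudodifferential operator near $p$. This goes back to \cite{BdM}. With analyticity assumed only near $p$, it follows by taking the normal derivative in the formula for the Poisson kernel in \cite[Section~2]{BLU}. We prove the converse implications.

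1. Let $\tilde h$ be given by Proposition~\ref{prop:borel}. Choose a smooth metric $g_1$ on $M$ that equals $dt^2+\tilde h$ near $p$, and let $q_1=0$. The maps $\Lambda_1$ and $\Lambda$ are both classical analytic pseudodifferential operators near $p$. They have the same formal symbol, because the metrics have the same Taylor series at the boundary. Their difference thus has an analytic kernel near $(p,p)$. By Theorem~\ref{thm:BM}, $h=\tilde h$ near $p$.

2. Let $\chi$ be a boundary cut-off with small support that equals $1$ near $p$. Let $u_0$ solve $Pu_0=0$ with boundary value $\chi$. Then $\del_\nu u_0=\Lambda\chi$ is analytic near $p$. Choose a smooth positive function $c$ on $M$ that equals $u_0$ near $p$, and put
\[
 g^\flat=c^{4/(n-2)}g,\qquad q^\flat=c^{-(n+2)/(n-2)}Pc .
\]
Then $(-\Delta_{g^\flat}+q^\flat)v=c^{-(n+2)/(n-2)}P(cv)$, and $q^\flat=0$ near $p$. Near $p$ the DN map of this operator is $\Lambda-\del_\nu c$, which is a classical analytic pseudodifferential operator.

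By part 1, $g^\flat$ is analytic in its own boundary normal coordinates. The transition from the boundary normal coordinates of $g$ to those of $g^\flat$ is thus a smooth conformal map between analytic metrics. By Lemma~\ref{lem:conf}, its conformal factor is analytic up to the boundary. So $c$ is analytic near $p$, and so is $q=c^{-1}\Delta_gc$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Carleman estimates}\label{app:carl}

Let $\varphi$ be strictly pseudoconvex on the closure of a bounded open set $N$, and let $q\in L^\infty$. By \cite[Theorem~28.2.3]{Ho}, for large $\tau$,
\[
 \tau^{3/2}\|e^{\tau\varphi}v\|\leq C\|e^{\tau\varphi}Pv\|,\qquad v\in C_c^\infty(N).
\]
By duality, for each $f\in L^2(N)$ the equation $Pw=f$ has a solution in $N$ with $\|e^{-\tau\varphi}w\|\leq C\|e^{-\tau\varphi}f\|$.

The weight $e^{-\lambda|x-x^*|^2}$ and the usual cut-off argument give, for solutions of $Pv=0$ and concentric balls about $x^*$,
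\begin{equation}\label{eq:3ball}
 \|v\|_{L^2(B_{\varrho+s})}\leq C_s\|v\|_{L^2(B_\varrho)}^{\theta}\|v\|_{L^2(B_{2\varrho})}^{1-\theta},\qquad\theta=\theta(s)\to1\ \text{ as }s\to0 .
\end{equation}
Chains of such inequalities propagate smallness, with some H\"older exponent, from any ball to any compact subset of a connected open set.

\subsection{Harmonic polynomials}\label{app:harm}

Let $\sD$ act as multiplication by $j$ on the spherical harmonics of degree $j$. Put $\nu=(n-2)/2>0$, $\sJ=\sD+\nu$ and $(f,f')=\int_\Sp(\sJ f)f'$. On harmonic polynomials in the variable $v$, define
\[
 p_\alpha=\del_\alpha,\qquad k_\alpha=2v_\alpha\sJ-|v|^2\del_\alpha,\qquad L_{\alpha\beta}=v_\beta\del_\alpha-v_\alpha\del_\beta .
\]
These are first-order pseudodifferential operators on $\Sp$.

For harmonic $f,f'$ of degrees $j$ and $j+1$, the divergence theorem gives $\int_\Sp f\,\del_\alpha f'=(2j+n)\int_\Sp v_\alpha ff'$. Hence $k_\alpha=p_\alpha^*$. Direct computation gives
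\begin{equation}\label{eq:alg}
 p_\alpha\sD=(\sD+1)p_\alpha,\qquad[p_\alpha,k_\beta]=2\delta_{\alpha\beta}\sJ+2L_{\alpha\beta}.
\end{equation}

\begin{lemma}\label{lem:harm}
Let $n_\alpha$ be a unit vector, $p_n=n_\alpha p_\alpha$ and $\ell_\alpha=L_{\alpha\beta}n_\beta$. If $w$ has degree $j$ and $J=j+\nu$, then
\[
 J^2|w|^2-|\ell w|^2\geq\nu^2|w|^2,\qquad|p_nw|^2+J^2|w|^2-|\ell w|^2\geq cJ^2|w|^2 .
\]
\end{lemma}

\begin{proof}
We have $|\ell w|^2\leq\sum_{\alpha<\beta}|L_{\alpha\beta}w|^2=(J^2-\nu^2)|w|^2$, which is the first inequality. At $(v,\xi)\in T^*\Sp$, the operators $p_n^*p_n$ and $\ell_\alpha^*\ell_\alpha$ both have principal symbol $(n\cdot v)^2|\xi|^2+(n\cdot\xi)^2$. Hence $|p_nw|^2\geq|\ell w|^2-CJ|w|^2$. This gives the second inequality for large $J$. For bounded $J$ it follows from the first.
\end{proof}

\subsection{Conformal maps}

\begin{lemma}\label{lem:conf}
Let $n\geq3$, and let $g,g'$ be analytic up to the boundary near $0$ in $\{t\geq0\}$. Let $F$ be a local diffeomorphism of the half-space, smooth up to the boundary, with $F(0)=0$ and $F^*g'=e^{2\omega}g$. Then $F$ and $\omega$ are analytic up to the boundary near $0$.
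\end{lemma}

\begin{proof}
The transformation law of the Christoffel symbols expresses $\del^2F$ in terms of $x$ and $Y=(F,dF,\omega,d\omega)$. The transformation law of the Schouten tensor does the same for $\del^2\omega$. So $\del_iY=\Phi_i(x,Y)$ with $\Phi_i$ analytic. Integrating this system along the rays from $0$ shows that $Y$ is the restriction of an analytic function.
\end{proof}

\end{document}
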